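\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\mR}{\mathbb{R}}

\begin{document}

\title{Convergence of Iterative Proportional Fitting\\ via Marginal Screening}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The iterative proportional fitting procedure (IPFP, also called Sinkhorn's algorithm) rescales a probability measure to match prescribed margins, one margin at a time. A conjecture going back to Ireland and Kullback (1968) and Kullback (1968) states that it converges to the minimum relative entropy solution on general spaces. The proofs known to us require regularity conditions. We prove the conjecture assuming only that some measure with the prescribed margins has finite relative entropy. The space and the starting measure are arbitrary, and there may be any finite number of margins, overlapping or not. Convergence holds in relative entropy and in total variation. The proof screens the margins with a model-free utility, and shows by a truncation that small marginal utilities force joint optimality. With two margins and square integrable potentials, the error after $k$ steps is $O(1/k)$, and the exponent is optimal. With more margins we obtain a polynomial rate. For infinitely many margins, we establish convergence and a sure screening property for a procedure that selects margins by a distance-based utility.
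\end{abstract}

\noindent{\bf Key words}: Entropic optimal transport, $I$-projection, marginal utility, Sinkhorn's algorithm, sure screening property.

\medskip
\noindent Running Head: Convergence of the IPFP

\section{INTRODUCTION}

Many problems ask for the distribution that has given margins and is closest in relative entropy to a reference distribution. Examples are the adjustment of contingency tables (Deming and Stephan, 1940), matrix scaling (Sinkhorn, 1964), the Schr\"odinger bridge problem (Fortet, 1940) and entropic optimal transport (Cuturi, 2013). The standard algorithm is the IPFP, which multiplies the current fit by the factor that corrects one margin and then moves to the next margin.

Ireland and Kullback (1968) and Kullback (1968) extended the IPFP from tables to densities, but the convergence argument proposed for densities was incomplete. Csisz\'ar (1975) proved convergence on finite spaces whenever a solution exists. R\"uschendorf (1995) recorded the general statement as a conjecture, and verified it for two margins under regularity conditions. L\'eger (2021) showed that the two \emph{margins} of the iterates converge at rate $1/k$ with no such conditions, but this does not identify the limit of the joint law. Nutz and Wiesel (2023) proved joint convergence in total variation for continuous costs satisfying an integrability condition, which covers the quadratic cost with sub-Gaussian margins. Ghosal and Nutz (2022) obtained the joint rate $1/k$ under conditions of a similar type. Exponential rates are available under light tails or log-concavity assumptions (Conforti, Durmus and Greco, 2023; Eckstein, 2025). For more than two margins, Di Marino and Gerolin (2020) and Carlier (2022) treated bounded costs on product spaces. To our knowledge, the conjecture has remained open even for two margins. The obstacle is that the accumulated scaling factors can diverge, so that small marginal errors may be multiplied by large quantities.

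In this paper, we prove the conjecture. Our approach has parallels with the feature screening method of Li, Zhong and Zhu (2012). They examined a joint law only through marginal utilities. Their utility, the distance correlation, is model-free: it vanishes exactly when two laws of a low dimensional statistic coincide, namely the joint law of a predictor and the response and its version under independence. They controlled all the utilities at once, and handled unbounded terms by truncation. We likewise give each margin a model-free utility, which now compares its target law with its law under the current fit. We show that the joint law converges as soon as the largest utility after $k$ steps is $o(1/k)$ along a subsequence. This condition is automatic for the cyclic, random and greedy IPFP. For finitely many margins we use a Hellinger utility. For infinitely many margins we also use the distance-based utility, together with the uniform exponential bound for its sample version.

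The new step is a one-sided truncation. We lower the current fit until none of its margins exceeds its target. Large scaling factors then do no harm, however large they are. The small factors remain, but their logarithms have second moments bounded by the entropy gained in the corresponding steps. The truncation resembles the rounding step that Altschuler, Weed and Rigollet (2017) used for matrices. Once it is in place, the argument follows the pattern of the Hilbert space proofs of Boyle and Dykstra (1986) and Jones (1987).

The same truncation yields rates. For two margins we obtain the rate $1/k$ for every nonnegative square integrable cost. Thus fourth moments suffice for the quadratic cost. For more margins we obtain a polynomial rate under the same condition.

Section 2 describes the procedures and states the results. Section 3 works out four examples, and Section 4 lists the questions that remain. The proofs are in the Appendix.

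\section{PROPORTIONAL FITTING USING MARGINAL UTILITIES}

\subsection{Some Preliminaries}

Let $R$ be a probability measure on a measurable space $\cX$. For each $a$ in an index set $\cA$, let $T_a$ be a measurable map from $\cX$ into a measurable space carrying a probability measure $\mu_a$. We call $Q^a=Q\circ T_a^{-1}$ the $a$th \emph{margin} of a measure $Q$, and $\mu_a$ its \emph{target}. The relative entropy is $D(P\|Q)=\int\log(dP/dQ)\,dP$ if $P\ll Q$, and is infinite otherwise. Define
\[
\cE=\{P: P^a=\mu_a\text{ for all }a\in\cA\},\qquad D^\star=\inf_{P\in\cE}D(P\|R).
\]
A minimizer $P^\star$ is called the \emph{$I$-projection} of $R$ on $\cE$. We write $u^+=\max(u,0)$ and $u^-=\max(-u,0)$, and $\|\cdot\|_a$ denotes the norm of $L^2(\mu_a)$.

Let $H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$ be the squared Hellinger distance. Recall that $H$ is a metric, that it does not increase when we pass to margins, and that
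\begin{equation}\label{basic}
\|P-Q\|_1^2/4\le H^2(P,Q)\le D(P\|Q),
\end{equation}
where $\|\cdot\|_1$ is the total variation norm. Our first marginal utility is
\[
\omega_a(Q)=H^2(\mu_a,Q^a).
\]

The second utility is the two-sample counterpart of the distance covariance of Sz\'ekely, Rizzo and Bakirov (2007). Suppose that $T_a$ takes values in the unit ball of $\mR^d$, where $d$ may depend on $a$. Any Euclidean statistic can be brought into this form by a one-to-one transformation. Let $U,U'\sim\mu_a$ and $V,V'\sim Q^a$ be independent, with characteristic functions $\phi_U$ and $\phi_V$. The \emph{distance utility} is
\begin{equation}\label{energy}
e_a(Q)=2E|U-V|-E|U-U'|-E|V-V'|
=\int_{\mR^d}\frac{|\phi_U(t)-\phi_V(t)|^2}{c_d\,|t|^{1+d}}\,dt,
\end{equation}
where $c_d=\pi^{(1+d)/2}/\Gamma\{(1+d)/2\}$. See Sz\'ekely and Rizzo (2013) for the identity. Each utility is zero if and only if $Q^a=\mu_a$. Writing $e_a(Q)=-\iint|u-v|\,d\nu(u)\,d\nu(v)$ with $\nu=\mu_a-Q^a$, we see that
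\begin{equation}\label{compare}
e_a(Q)\le2\|\nu\|_1^2\le8\,\omega_a(Q).
\end{equation}

\subsection{A Screening and Fitting Procedure}

The IPFP starts from $Q_0=R$. At step $k$ it selects an index $a_k$ and sets
\begin{equation}\label{step}
dQ_k=h_k(T_{a_k})\,dQ_{k-1},\qquad h_k=\frac{d\mu_{a_k}}{dQ_{k-1}^{a_k}}.
\end{equation}
The step is defined if $\mu_{a_k}\ll Q_{k-1}^{a_k}$, and it gives $Q_k^{a_k}=\mu_{a_k}$. Its \emph{gain} is
\[
\delta_k=D(\mu_{a_k}\|Q_{k-1}^{a_k})=\int\log h_k\,d\mu_{a_k}.
\]
We denote the set of margins selected so far by $\widehat\cD_k=\{a_1,\ldots,a_k\}$.

For $\cA=\{1,\ldots,p\}$ we consider three selection rules. The \emph{cyclic rule} visits $1,\ldots,p$ repeatedly in this order, and gives the classical IPFP. The \emph{random rule} draws the $a_k$ independently and uniformly. The \emph{greedy rule} ranks the margins by $\omega_a(Q_{k-1})$ and selects one at the top.

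When $\cA$ is infinite, we screen the margins before fitting them. Assume that each $T_a$ takes values in a Euclidean unit ball. Let $\cA_1\subseteq\cA_2\subseteq\cdots$ be nonempty candidate sets with union $\cA$, and let $\varepsilon_r\ge0$ be tolerances. Round $r$ of the \emph{two-stage procedure} starts from the current fit $Q$ and proceeds as follows.
\begin{enumerate}
\item \emph{Screening.} Select $a$ with $e_a(Q)\ge\sup_{b\in\cA_r}e_b(Q)-\varepsilon_r$, and fit it by (\ref{step}).
\item \emph{Backfitting.} Apply the greedy rule within the selected set until
$k\sum_{a\in\widehat\cD_k}\omega_a(Q_k)\le1/r$, where $k$ is the total number of steps taken.
\end{enumerate}
Alternating between selection and refitting is a familiar scheme; see Della Pietra, Della Pietra and Lafferty (1997).

The screening stage needs no marginal densities. Suppose that $\cA_r$ is finite. For each candidate $a$, draw $n_r$ independent pairs $(U_i,V_i)$ from $\mu_a\otimes Q^a$. Let $\widehat e_a$ be the $U$-statistic with kernel $|U_i-V_j|+|U_j-V_i|-|U_i-U_j|-|V_i-V_j|$. This kernel has mean $e_a(Q)$ and lies in $[-4,4]$. As in Li, Zhong and Zhu (2012), Hoeffding's (1963) inequality for $U$-statistics and a union bound give
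\begin{equation}\label{uniform}
\Pr\Big\{\max_{a\in\cA_r}|\widehat e_a-e_a(Q)|\ge\varepsilon\Big\}
\le2|\cA_r|\exp\big(-\lfloor n_r/2\rfloor\varepsilon^2/32\big).
\end{equation}
If $\log(r|\cA_r|)=o(n_r)$, the Borel--Cantelli lemma shows that maximizing $\widehat e_a$ meets the screening requirement with $\varepsilon_r\to0$ almost surely.

\subsection{Theoretical Properties}

We use the following conditions. The last two concern $\cA=\{1,\ldots,p\}$.
\begin{itemize}
\item[(C1)] Some $P\in\cE$ satisfies $D(P\|R)<\infty$.
\item[(C2)] The utilities satisfy $\liminf_{k\to\infty}\,k\max_{1\le a\le p}\omega_a(Q_k)=0$.
\item[(C3)] The $I$-projection has the form $dP^\star/dR=\exp\{\sum_a\varphi_a(T_a)\}$, where the potentials $\varphi_a\in L^1(\mu_a)$ are real-valued and $B=1+\sum_a\|\varphi_a^+\|_a$ is finite.
\end{itemize}
Condition (C1) says that the minimization problem has a finite value, and is the hypothesis of Csisz\'ar's theorem for finite spaces. It guarantees that all steps are defined, by Lemma 1 below. Condition (C2) is a requirement on the selection rule, which we verify for all three rules. Condition (C3) is needed only for rates.

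\begin{theorem}
Let $\cA$ be finite. Under (C1) and (C2), the $I$-projection $P^\star$ exists, is unique, and satisfies
\begin{equation}\label{main}
D(P^\star\|Q_k)=\sum_{j>k}\delta_j\longrightarrow0
\qquad\text{and}\qquad\|Q_k-P^\star\|_1\longrightarrow0.
\end{equation}
Condition (C1) implies (C2) for the cyclic rule, for the greedy rule, and almost surely for the random rule. Conversely, if all steps of the cyclic rule are defined and $\sum_j\delta_j<\infty$, then (C1) holds.
\end{theorem}

The cyclic case is the conjecture. Existence and uniqueness of $P^\star$ are due to Csisz\'ar (1975); the new assertion is (\ref{main}). The arguments of $D$ in (\ref{main}) cannot be interchanged. For instance, let $R$ be uniform on $\{(0,0),(0,1),(1,1)\}$, and let both coordinates have uniform targets. Then $P^\star$ gives no mass to $(0,1)$ while every $Q_k$ does, so that $D(Q_k\|P^\star)=\infty$.

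\begin{theorem}
Assume (C1) and (C3). If $p=2$, the cyclic rule satisfies
\begin{equation}\label{rate2}
D(P^\star\|Q_k)\le72B^2/k,\qquad k\ge1.
\end{equation}
For general $p$, put $\ell=p$ for the cyclic rule and $\ell=1$ for the greedy rule. Then
\begin{equation}\label{ratep}
D(P^\star\|Q_{r\ell})\le B\,(16p\ell B/r)^{\kappa},\qquad r\ge1,
\end{equation}
where $\kappa=1/(1+8\ell\sqrt p)$.
\end{theorem}

Example 2 shows that the exponent in (\ref{rate2}) is optimal. We make no such claim for (\ref{ratep}).

For a general index set, call a margin \emph{active} if removing its constraint strictly lowers $D^\star$, and let $\cD$ be the set of active margins. An active margin may have zero utility under $R$, and a single pass of screening would then miss it. The next theorem shows that the two-stage procedure selects it after finitely many rounds.

\begin{theorem}
Assume (C1) and $\varepsilon_r\to0$. Then every round of the two-stage procedure ends, the $I$-projection exists and is unique, and (\ref{main}) holds. Moreover, $\cD\subseteq\bigcup_k\widehat\cD_k$.
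\end{theorem}

\section{EXAMPLES}

\noindent{\bf Example 1.} Consider entropic optimal transport with $p$ margins. Here $\cX$ is a product space, $T_a$ is the $a$th coordinate, and $\Pi=\mu_1\otimes\cdots\otimes\mu_p$. Given a measurable cost $c\ge0$, let $dR=Z^{-1}e^{-c}d\Pi$, where $Z\le1$ is the normalizing constant. If $c\in L^1(\Pi)$, then $D^\star\le D(\Pi\|R)\le\int c\,d\Pi$, and Theorem 1 applies. We now show that $c\in L^2(\Pi)$ implies (C3) with
\begin{equation}\label{Bcost}
B\le1+(p+1)\|c\|_{L^2(\Pi)}.
\end{equation}

Let $\bar c_a(x_a)$ be the integral of $c$ over the other coordinates. Suppose that $\exp(\sum_b\psi_b)R$ has $a$th margin $\mu_a$, where $\psi_b\in L^1(\mu_b)$ and $\sum_b\int\psi_b\,d\mu_b\ge0$. Jensen's inequality in the other coordinates gives the standard bound
\begin{equation}\label{jensen}
\psi_a-\int\psi_a\,d\mu_a\le\bar c_a+\log Z-\sum_b\int\psi_b\,d\mu_b\le\bar c_a .
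\end{equation}
Under the cyclic rule, $\Phi_k=\log(dQ_k/dR)$ is a sum of functions of single coordinates, and $\int\Phi_k\,d\Pi=\sum_{j\le k}\delta_j\in[0,D^\star]$. Applying (\ref{jensen}) to each summand at its latest update gives $\Phi_k\le D^\star+\sum_a\bar c_a$ for $k\ge p$.

By Theorem 1, a subsequence of $\Phi_k$ converges almost surely to $\Phi=\log(dP^\star/dR)$. By Fatou's lemma, $\Phi\in L^1(\Pi)$. The identity $\Phi(x)=\sum_a\Phi(x_a,x'_{-a})-(p-1)\Phi(x')$ holds for almost all $(x,x')$, because it holds for each $\Phi_k$. Integrating over $x'$ shows that $\Phi=\sum_a\varphi_a$ with integrable terms. Their means add up to $D^\star$, so we may take each mean to be $D^\star/p$. Then (\ref{jensen}) gives $\varphi_a\le\bar c_a+D^\star/p$, which proves (\ref{Bcost}).

For the quadratic cost on $\mR^d\times\mR^d$, second moments of the targets therefore give convergence, and fourth moments give the rate $1/k$.

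\medskip
\noindent{\bf Example 2.} The exponent in (\ref{rate2}) cannot be improved, even for bounded potentials. Let $\cX$ consist of the triples $(i,s,t)$ with $i\ge1$ and $s,t\in\{0,1\}$, and let $T_1=(i,s)$ and $T_2=(i,t)$. Put $m_i=6/(\pi i)^2$ and $\theta_i=2^{-i}$. Let $P(i,s,t)$ equal $m_i(1-\theta_i)/2$ if $s=t$, and $m_i\theta_i/2$ otherwise. Take the margins of $P$ as targets, and let $R$ be proportional to $e^tP$. Since $D(P'\|R)-D(P'\|P)$ is constant on $\cE$, we have $P^\star=P$, and (C3) holds.

The iterates have the form $Q_k=e^{v(i,t)-w(i,s)}P$, starting from $v(i,t)=t$. The two steps are
\[
e^{w(i,s)}=(1-\theta_i)e^{v(i,s)}+\theta_ie^{v(i,1-s)},\qquad
e^{-v(i,t)}=(1-\theta_i)e^{-w(i,t)}+\theta_ie^{-w(i,1-t)}.
\]
Each new value lies in $[0,1]$, and is within $2\theta_i$ of the value of the other function at the same argument. Hence $|v(i,t)-w(i,s)|\ge1/2$ for $s\ne t$ as long as $k\theta_i\le1/8$. For such $i$,
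\[
D(P^\star\|Q_k)=\int\{e^{v-w}-1-(v-w)\}\,dP\ge m_i\theta_i/10 .
\]
The smallest such $i$ gives a lower bound of order $1/(k\log^2k)$.

\medskip
\noindent{\bf Example 3.} The margins may overlap. Let $P_0$ be the law of $(X_1,X_2,X_3)$, let $R$ be the product of its univariate margins, and take its three bivariate margins as targets. This is the general version of fitting a table with no three-factor interaction. If $D(P_0\|R)<\infty$, the IPFP converges by Theorem 1. The densities may be unbounded or discontinuous, and may vanish on sets of positive measure.

\medskip
\noindent{\bf Example 4.} Projection pursuit density approximation (Friedman, Stuetzle and Schroeder, 1984; Huber, 1985) applies (\ref{step}) to one-dimensional projections of a law $P_0$ on $\mR^d$. Let $\cA$ be a dense set of directions, $T_a(x)=\tanh(a^{\rm T}x)$ and $\mu_a=P_0^a$. These margins determine the characteristic function of $P_0$, so $\cE=\{P_0\}$. By Theorem 3, the two-stage procedure satisfies $D(P_0\|Q_k)\to0$ whenever $D(P_0\|R)<\infty$.

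\section{DISCUSSION}

We have shown that the IPFP converges to the $I$-projection whenever the minimum relative entropy is finite. The proof needs no uniform bound on the scaling factors and no topology on the sample space. It does use the fact that the margin of $Q_k$ which was just fitted is a fixed measure. It therefore does not extend directly to successive $I$-projections on general linear or convex families.

Three questions remain. First, we do not know whether the rate $1/k$ holds under (C3) when $p\ge3$. Second, we have not verified (C2) for an arbitrary rule that visits each margin infinitely often. Third, Theorem 3 relies on backfitting. For greedy projection pursuit without backfitting, Huber (1985) obtained weak convergence. Our argument does not upgrade this to convergence in relative entropy, because the cost of the truncation grows with the number of selected margins.

\section*{APPENDIX}
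\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}
\subsection*{Appendix A: Some Lemmas}

The first lemma is classical (Kullback, 1968; Csisz\'ar, 1975).

\begin{lemma}
If $P\in\cE$ and $D(P\|R)<\infty$, then all steps are defined, and
\begin{equation}\label{pyth}
D(P\|R)=D(P\|Q_k)+\sum_{j\le k}\delta_j\qquad\text{for all }k.
\end{equation}
Thus (C1) implies that $\mu_a\ll Q_k^a$ for all $a$ and $k$, and that $\sum_j\delta_j\le D^\star$.
\end{lemma}

\begin{proof}
Suppose that $D(P\|Q_{k-1})<\infty$. Passing to margins gives $\delta_k<\infty$, so the step is defined and $\log h_k\in L^1(\mu_{a_k})$. In particular, $h_k(T_{a_k})>0$ holds $P$-almost surely. Hence $P\ll Q_k$, and $\log(dP/dQ_k)=\log(dP/dQ_{k-1})-\log h_k(T_{a_k})$. Integrate with respect to $P$ and use induction.
\end{proof}

In the rest of this appendix we assume only that
\begin{equation}\label{standing}
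\mu_a\ll Q_k^a\ \text{ for all $a$ and $k$},\qquad\text{and}\qquad\sum_j\delta_j<\infty.
\end{equation}
Let $\rho(g)=g-1+e^{-g}$. This function is nonnegative, and $\rho(g)\ge g^2/2$ for $g\le0$. Since $\int h_j^{-1}d\mu_{a_j}=Q_{j-1}^{a_j}(h_j>0)\le1$, we have
\begin{equation}\label{negative}
\|(\log h_j)^-\|_{a_j}^2\le2\int\rho(\log h_j)\,d\mu_{a_j}\le2\delta_j .
\end{equation}
There is no such bound for $(\log h_j)^+$. The next lemma removes the need for one. Write $q_k=dQ_k/dR=\prod_{j\le k}h_j(T_{a_j})$.

\begin{lemma}
Let $S\subseteq\cA$ be a nonempty finite set containing $\widehat\cD_k$, and let $W=\sum_{a\in S}\omega_a(Q_k)$. There is a nonnegative measure $\widetilde Q\le Q_k$, with density $\tilde q$ relative to $R$, such that:
\begin{itemize}
\item[(i)] for each $a\in S$, $\widetilde Q^a=(1-\eta_a)\mu_a$, where $0\le\eta_a\le1$ and $\|\eta_a\|_a^2\le8W$;
\item[(ii)] $1-\widetilde Q(\cX)\le\sqrt{8W}$;
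\item[(iii)] $\int\tilde q\log\tilde q\,dR\le\sum_{j\le k}\delta_j+4\sqrt W\sum_{j\le k}\sqrt{\delta_j}$.
\end{itemize}
\end{lemma}

\begin{proof}
For $a\in S$, let $g_a=(d\mu_a/dQ_k^a)(T_a)$ be the factor that would fit margin $a$. The probability measure $P_a=g_aQ_k$ has $a$th margin $\mu_a$, and $\omega_a(Q_k)=\int(\sqrt{g_a}-1)^2dQ_k$. Define
\[
\tau=\min\Big(1,\ \min_{a\in S}g_a\Big),\qquad\widetilde Q=\tau Q_k .
\]
Then $\widetilde Q=(1-\xi_a)P_a$, where $\xi_a=1-\tau/g_a\in[0,1]$ on $\{g_a>0\}$ and $\xi_a=0$ elsewhere. Define $\eta_a$ by $\eta_a(T_a)=E_{P_a}(\xi_a\mid T_a)$, so that $\widetilde Q^a=(1-\eta_a)\mu_a$. By Jensen's inequality and $\tau\le g_a$,
\[
\|\eta_a\|_a^2\le\int\xi_a^2\,dP_a
=\int_{g_a>0}\frac{(g_a-\tau)^2}{g_a}\,dQ_k
\le4\int(\sqrt{g_a}-\sqrt\tau)^2\,dQ_k .
\]
At each point, $\tau$ equals $1$, $g_a$, or $g_b$ for some $b\ne a$. In all three cases
\[
(\sqrt{g_a}-\sqrt\tau)^2\le2\sum_{b\in S}(\sqrt{g_b}-1)^2 .
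\]
This proves (i). Part (ii) follows from $1-\widetilde Q(\cX)=\int\eta_a\,d\mu_a$.

For $j\le k$ we have $\widetilde Q^{a_j}\le\mu_{a_j}$, so $\log h_j(T_{a_j})$ is $\widetilde Q$-integrable. Using $\tilde q\le q_k$ and then $\eta_{a_j}\ge0$, we obtain
\begin{align*}
\int\tilde q\log\tilde q\,dR
&\le\int\log q_k\,d\widetilde Q
=\sum_{j\le k}\int(1-\eta_{a_j})\log h_j\,d\mu_{a_j}\\
&\le\sum_{j\le k}\delta_j+\sum_{j\le k}\int\eta_{a_j}(\log h_j)^-\,d\mu_{a_j}.
\end{align*}
By the Cauchy--Schwarz inequality, (i) and (\ref{negative}), the last integral is at most $\sqrt{8W}\sqrt{2\delta_j}$. This proves (iii).
\end{proof}

\begin{lemma}
Suppose that $k\sum_{a\in\widehat\cD_k}\omega_a(Q_k)\to0$ along a subsequence. Along a further subsequence, $q_k$ converges weakly in $L^1(R)$ to the density of a probability measure $P$ with $D(P\|R)\le\sum_{j\ge1}\delta_j$.
\end{lemma}

\begin{proof}
Put $\Delta=\sum_{j\ge1}\delta_j$. Apply Lemma 2 with $S=\widehat\cD_k$, and denote the resulting quantities by $W_k$ and $\tilde q_k$. Since $\sum_{j\le k}\sqrt{\delta_j}\le\sqrt{k\Delta}$, along the subsequence we have
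\[
\int\tilde q_k\log\tilde q_k\,dR\le\Delta+4\sqrt{kW_k\Delta}=\Delta+o(1),
\qquad
\int|q_k-\tilde q_k|\,dR\le\sqrt{8W_k}\to0 .
\]
The first bound makes the $\tilde q_k$ uniformly integrable. By the Dunford--Pettis theorem, a further subsequence converges weakly in $L^1(R)$ to some $q\ge0$. By the second bound, $q_k$ has the same weak limit, and so $\int q\,dR=1$.

The functional $f\mapsto\int f\log f\,dR$ is convex on the nonnegative functions in $L^1(R)$. It is lower semicontinuous in norm by Fatou's lemma, because $f\log f\ge-1/e$. It is therefore weakly lower semicontinuous, and $\int q\log q\,dR\le\Delta$.
\end{proof}

\renewcommand{\theequation}{B.\arabic{equation}}
\setcounter{equation}{0}
\subsection*{Appendix B: Proof of Theorem 1}

Assume (C1) and (C2). Lemma 1 gives (\ref{standing}). Take a subsequence along which $k\max_a\omega_a(Q_k)\to0$, and let $P$ be given by Lemma 3. Along the further subsequence, $Q_k^a$ converges to $P^a$ on every measurable set. It also converges to $\mu_a$ by (\ref{basic}). Thus $P\in\cE$, and Lemmas 1 and 3 give
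\begin{equation}\label{sandwich}
D^\star\le D(P\|R)\le\sum_{j\ge1}\delta_j\le D^\star .
\end{equation}
Hence $P$ is a minimizer and $\sum_j\delta_j=D^\star$. For any minimizer $P^\star$, identity (\ref{pyth}) now reads $D(P^\star\|Q_k)=\sum_{j>k}\delta_j$, for every $k$. Together with (\ref{basic}), this proves (\ref{main}). It also proves uniqueness, since every minimizer is the limit of the same sequence.

We next deduce (C2) from (\ref{standing}). For the greedy rule, (\ref{basic}) gives
\begin{equation}\label{greedy}
\max_a\omega_a(Q_k)=\omega_{a_{k+1}}(Q_k)\le\delta_{k+1}.
\end{equation}
The right side is summable, so (C2) holds.

For the other rules, let $K$ be the set of $k\ge0$ such that $\{a_{k+1},\ldots,a_{k+p}\}=\cA$. If $k\in K$, each target $\mu_a$ is a margin of one of $Q_{k+1},\ldots,Q_{k+p}$. Also $H^2(Q_{j-1},Q_j)=\omega_{a_j}(Q_{j-1})\le\delta_j$. The triangle inequality therefore gives
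\begin{equation}\label{cyclic}
\max_a\omega_a(Q_k)\le\Big(\sum_{j=k+1}^{k+p}\sqrt{\delta_j}\Big)^2\le p\sum_{j=k+1}^{k+p}\delta_j,\qquad k\in K.
\end{equation}
The right side is summable in $k$, so (C2) holds whenever $\sum_{k\in K}1/(k+1)=\infty$. For the cyclic rule, $K$ contains every $k$. For the random rule, the events $\{rp\in K\}$, $r\ge0$, are independent and have probability $p!/p^p$. Hence $K$ has positive lower density almost surely, and the series diverges.

Finally, suppose that all steps of the cyclic rule are defined and that $\sum_j\delta_j<\infty$. Given $a$ and $k$, choose $j>k$ with $a_j=a$. Then $\mu_a\ll Q_{j-1}^a\ll Q_k^a$, so (\ref{standing}) holds. This gives (C2), and Lemma 3 produces $P\in\cE$ with $D(P\|R)<\infty$ as above. \hfill$\Box$

\renewcommand{\theequation}{C.\arabic{equation}}
\setcounter{equation}{0}
\subsection*{Appendix C: Proof of Theorem 2}

Under (C3), $R$ and $P^\star$ are equivalent. By induction, every $Q_k$ is equivalent to $P^\star$. Define
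\[
u_{a,k}=\sum_{j\le k:\,a_j=a}\log h_j-\varphi_a\in L^1(\mu_a),\qquad
U_k=\sum_au_{a,k}(T_a).
\]
Then $Q_k=e^{U_k}P^\star$. Write $G_k=D(P^\star\|Q_k)=-\sum_a\int u_{a,k}\,d\mu_a$. We have $G_k-G_{k+1}=\delta_{k+1}$ and $G_0=D^\star\le B-1$.

Apply Lemma 2 with $S=\cA$, and let $W_k=\sum_a\omega_a(Q_k)$. Since $\widetilde Q\le Q_k$,
\[
-\sum_a\int u_{a,k}(1-\eta_a)\,d\mu_a=-\int U_k\,d\widetilde Q
\le\int(e^{-U_k}-1)\,d\widetilde Q\le1-\widetilde Q(\cX).
\]
Adding $-\sum_a\int u_{a,k}\eta_a\,d\mu_a$ to both sides and using parts (i) and (ii), we get
\begin{equation}\label{gap}
G_k\le\sqrt{8W_k}\,\Big(1+\sum_a\|u_{a,k}^-\|_a\Big).
\end{equation}
Moreover, (\ref{negative}) implies that
\begin{equation}\label{crude}
\sum_a\|u_{a,k}^-\|_a\le B-1+\sum_{j\le k}\sqrt{2\delta_j}.
\end{equation}

We first treat $p=2$, where the left side of (\ref{crude}) stays bounded. For all real $u$ and $g$,
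\begin{equation}\label{pointwise}
\{(u+g)^-\}^2\le(u^-)^2+2u^-(e^{-g}-1)+2\rho(g).
\end{equation}
Indeed, $(u+g)^-\le|u^--z|$ for every $z\le g$. If $g<0$, take $z=g$, and use $-g\le e^{-g}-1$ and $g^2\le2\rho(g)$. If $g\ge0$, take $z=1-e^{-g}$, and use $\rho(g)=-\log(1-z)-z\ge z^2/2$.

Let $k\ge1$, and suppose that step $k+1$ fits margin 1; the other case is symmetric. Then the second margin of $Q_k$ is $\mu_2$. Abbreviate $u=u_{1,k}(T_1)$ and $v=u_{2,k}(T_2)$. The quantity $u^--v^+=(-u)^+-v^+$ is nonpositive when $u+v\ge0$, and nonnegative when $u+v\le0$. Hence $(u^--v^+)(e^{u+v}-1)\le0$, that is,
\[
u^-e^{u+v}+v^+\le u^-+v^+e^{u+v}.
\]
Integrate with respect to $P^\star$. The two terms containing $v^+$ have the same finite integral, because $Q_k$ and $P^\star$ have the same second margin. Therefore $\int u^-\,dQ_k\le\int u^-\,dP^\star$. The first margin of $Q_k$ is $h_{k+1}^{-1}\mu_1$, so this says that
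\[
\int u_{1,k}^-\,(h_{k+1}^{-1}-1)\,d\mu_1\le0 .
\]
Now integrate (\ref{pointwise}) with $g=\log h_{k+1}$. By (\ref{negative}),
\[
\|u_{1,k+1}^-\|_{L^2(\mu_1)}^2\le\|u_{1,k}^-\|_{L^2(\mu_1)}^2+2\delta_{k+1},
\]
while $u_{2,k+1}=u_{2,k}$. Using (\ref{crude}) for the first step, we conclude that for all $k\ge1$,
\[
\sum_a\|u_{a,k}^-\|_a^2\le\big(B-1+\sqrt{2\delta_1}\big)^2+2\sum_{j\ge2}\delta_j
\le2(B-1)^2+4D^\star\le2B^2 .
\]
The last factor in (\ref{gap}) is thus at most $1+2B\le3B$. One margin of $Q_k$ is exact, so $W_k\le\delta_{k+1}$. Consequently $G_k^2\le72B^2(G_k-G_{k+1})$. As long as $G_{k+1}>0$, this gives $1/G_{k+1}\ge1/G_k+1/(72B^2)$. Since $G_1\le72B^2$, (\ref{rate2}) follows.

We turn to general $p$, and use a recursion from the analysis of greedy algorithms by DeVore and Temlyakov (1996). Put
\[
\gamma_r=G_{r\ell},\qquad s_r=\sum_{j=r\ell+1}^{(r+1)\ell}\sqrt{\delta_j},\qquad
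b_r=B+\sum_{i<r}s_i,\qquad L=4\ell\sqrt p .
\]
By (\ref{greedy}) or (\ref{cyclic}), $W_{r\ell}\le ps_r^2$. Then (\ref{gap}), (\ref{crude}) and the Cauchy--Schwarz inequality give
\begin{equation}\label{two}
\gamma_r\le4\sqrt p\,b_rs_r,\qquad\gamma_{r+1}\le\gamma_r-s_r^2/\ell .
\end{equation}
The sequence $\gamma_r$ is nonincreasing, so we may assume that it is positive up to the index under consideration.

With $x=s_r/b_r$, (\ref{two}) gives $\gamma_{r+1}\le\gamma_r(1-x/L)\le\gamma_re^{-x/L}$. Also $b_{r+1}=b_r(1+x)\le b_re^x$. Hence $\gamma_r^Lb_r$ is nonincreasing, and $\gamma_r^Lb_r\le B^{L+1}$.

Next let $y_r=\gamma_r/b_r^2$. By (\ref{two}), $y_{r+1}\le y_r\{1-y_r/(16p\ell)\}$. So $1/y_{r+1}\ge1/y_r+1/(16p\ell)$, and $y_r\le16p\ell/r$. Combining the two bounds,
\[
\gamma_r^{2L+1}=(\gamma_r^Lb_r)^2\,y_r\le B^{2L+1}\cdot16p\ell B/r ,
\]
which is (\ref{ratep}). \hfill$\Box$

\subsection*{Appendix D: Proof of Theorem 3}

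Lemma 1 gives (\ref{standing}). During round $r$ the selected set has at most $r$ elements. If backfitting in this round never ended, we would have $\delta_{k+1}\ge\max_{a\in\widehat\cD_k}\omega_a(Q_k)\ge1/(r^2k)$ for all large $k$. This contradicts $\sum_j\delta_j<\infty$.

Let $k_r\ge r$ be the last step of round $r$. By the stopping rule, Lemma 3 applies along $(k_r)$. Let $P$ be the limit that it provides. Fix $b\in\cA$. For large $r$ we have $b\in\cA_{r+1}$, and the screening rule together with (\ref{basic}) and (\ref{compare}) gives
\[
e_b(Q_{k_r})\le8\,\delta_{k_r+1}+\varepsilon_{r+1}\longrightarrow0 .
\]
Along the subsequence of Lemma 3, the characteristic function of $Q_{k_r}^b$ converges pointwise to that of $P^b$. Fatou's lemma applied to (\ref{energy}) yields $e_b(P)=0$, so $P^b=\mu_b$. As $b$ was arbitrary, $P\in\cE$. Therefore (\ref{sandwich}) holds, and existence, uniqueness and (\ref{main}) follow as in Appendix B.

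Suppose that an active margin is never selected. Then $(Q_k)$ is also a sequence of IPFP iterates for the problem with that constraint removed. Lemma 1, applied to this problem, gives $\sum_j\delta_j<D^\star$. This contradicts (\ref{sandwich}). \hfill$\Box$

\section*{REFERENCES}
\begin{description}
\item Altschuler, J., Weed, J. and Rigollet, P. (2017), ``Near-linear time approximation algorithms for optimal transport via Sinkhorn iteration,'' \textit{Advances in Neural Information Processing Systems}, {\bf 30}.

\item Boyle, J. P. and Dykstra, R. L. (1986), ``A method for finding projections onto the intersection of convex sets in Hilbert spaces,'' in \textit{Advances in Order Restricted Statistical Inference}, New York: Springer, 28--47.

\item Carlier, G. (2022), ``On the linear convergence of the multimarginal Sinkhorn algorithm,'' \textit{SIAM Journal on Optimization}, {\bf 32}, 786--794.

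\item Conforti, G., Durmus, A. and Greco, G. (2023), ``Quantitative contraction rates for Sinkhorn algorithm: beyond bounded costs and compact marginals,'' arXiv:2304.04451.

\item Csisz\'ar, I. (1975), ``$I$-divergence geometry of probability distributions and minimization problems,'' \textit{Annals of Probability}, {\bf 3}, 146--158.

\item Cuturi, M. (2013), ``Sinkhorn distances: lightspeed computation of optimal transport,'' \textit{Advances in Neural Information Processing Systems}, {\bf 26}.

\item Della Pietra, S., Della Pietra, V. and Lafferty, J. (1997), ``Inducing features of random fields,'' \textit{IEEE Transactions on Pattern Analysis and Machine Intelligence}, {\bf 19}, 380--393.

\item Deming, W. E. and Stephan, F. F. (1940), ``On a least squares adjustment of a sampled frequency table when the expected marginal totals are known,'' \textit{Annals of Mathematical Statistics}, {\bf 11}, 427--444.

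\item DeVore, R. A. and Temlyakov, V. N. (1996), ``Some remarks on greedy algorithms,'' \textit{Advances in Computational Mathematics}, {\bf 5}, 173--187.

\item Di Marino, S. and Gerolin, A. (2020), ``An optimal transport approach for the Schr\"odinger bridge problem and convergence of Sinkhorn algorithm,'' \textit{Journal of Scientific Computing}, {\bf 85}, 27.

\item Eckstein, S. (2025), ``Hilbert's projective metric for functions of bounded growth and exponential convergence of Sinkhorn's algorithm,'' \textit{Probability Theory and Related Fields}.

\item Fortet, R. (1940), ``R\'esolution d'un syst\`eme d'\'equations de M. Schr\"odinger,'' \textit{Journal de Math\'ematiques Pures et Appliqu\'ees}, {\bf 19}, 83--105.

\item Friedman, J. H., Stuetzle, W. and Schroeder, A. (1984), ``Projection pursuit density estimation,'' \textit{Journal of the American Statistical Association}, {\bf 79}, 599--608.

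\item Ghosal, P. and Nutz, M. (2022), ``On the convergence rate of Sinkhorn's algorithm,'' arXiv:2212.06000.

\item Hoeffding, W. (1963), ``Probability inequalities for sums of bounded random variables,'' \textit{Journal of the American Statistical Association}, {\bf 58}, 13--30.

\item Huber, P. J. (1985), ``Projection pursuit,'' \textit{Annals of Statistics}, {\bf 13}, 435--475.

\item Ireland, C. T. and Kullback, S. (1968), ``Contingency tables with given marginals,'' \textit{Biometrika}, {\bf 55}, 179--188.

\item Jones, L. K. (1987), ``On a conjecture of Huber concerning the convergence of projection pursuit regression,'' \textit{Annals of Statistics}, {\bf 15}, 880--882.

\item Kullback, S. (1968), ``Probability densities with given marginals,'' \textit{Annals of Mathematical Statistics}, {\bf 39}, 1236--1243.

\item L\'eger, F. (2021), ``A gradient descent perspective on Sinkhorn,'' \textit{Applied Mathematics and Optimization}, {\bf 84}, 1843--1855.

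\item Li, R., Zhong, W. and Zhu, L. (2012), ``Feature screening via distance correlation learning,'' \textit{Journal of the American Statistical Association}, {\bf 107}, 1129--1139.

\item Nutz, M. and Wiesel, J. (2023), ``Stability of Schr\"odinger potentials and convergence of Sinkhorn's algorithm,'' \textit{Annals of Probability}, {\bf 51}, 699--722.

\item R\"uschendorf, L. (1995), ``Convergence of the iterative proportional fitting procedure,'' \textit{Annals of Statistics}, {\bf 23}, 1160--1174.

\item Sinkhorn, R. (1964), ``A relationship between arbitrary positive matrices and doubly stochastic matrices,'' \textit{Annals of Mathematical Statistics}, {\bf 35}, 876--879.

\item Sz\'ekely, G. J. and Rizzo, M. L. (2013), ``Energy statistics: a class of statistics based on distances,'' \textit{Journal of Statistical Planning and Inference}, {\bf 143}, 1249--1272.

\item Sz\'ekely, G. J., Rizzo, M. L. and Bakirov, N. K. (2007), ``Measuring and testing dependence by correlation of distances,'' \textit{Annals of Statistics}, {\bf 35}, 2769--2794.
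\end{description}

\end{document}
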